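\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,paralist}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Sc}{\mathcal R}
\newcommand{\h}{\mathfrak h}
\newcommand{\G}{\mathcal G}
\newcommand{\heat}{(\partial_s-\Delta)}

\title[Asymptotic cones of steady solitons and ancient flows]{Asymptotic Cones of Steady Gradient Ricci Solitons and Ancient Ricci Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the asymptotic cone of a steady gradient Ricci soliton with non-negative curvature operator is a convex cone in a quotient of Euclidean space by a compact linear group. The same is true for every ancient Ricci flow with bounded non-negative curvature operator. The result holds in all dimensions and requires neither symmetry nor non-collapsing. It follows from a version of Hamilton's strong maximum principle for collapsed limits of Ricci flows.
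\end{abstract}

\maketitle

\section{Introduction}

Steady solitons are the Ricci flows which move only by diffeomorphisms, and they arise as blow-up limits at slowly forming singularities \cite{Ham95}. In the gradient case they are given by a complete Riemannian manifold $(M^n,g)$ and a function $f$ with
\begin{equation}\label{eq soliton}
\Ric(g)=\nabla^2 f.
\end{equation}
The associated flow is $g(t)=\phi_t^*g$, where $\phi_t$ is generated by $-\nabla f$. When the curvature is non-negative, the basic invariant of a soliton at infinity is its asymptotic cone, the pointed Gromov--Hausdorff limit of $(M,r^{-2}g,o)$ as $r\to\infty$. The link of this cone is the ideal boundary $M(\infty)$.

For the cigar and the Bryant soliton the cone is a ray. Lai \cite{Lai24,Lai25} constructed three-dimensional flying wings asymptotic to sectors of every angle in $(0,\pi)$. Her method has since produced many solitons with non-negative curvature operator in higher dimensions, including the $O(p)\times O(q)$ symmetric solitons $\mathcal S^{p,q}_\theta$ of Lavoyer--Peachey \cite{LP25} and the families of Chan--Lai--Lee \cite{CLL}; see \cite{CCL} for K\"ahler examples. The solitons of \cite{Lai24,LP25,CLL} are collapsing limits of Deruelle's expanders \cite{Der16}. The cones of those expanders are very flexible, since every metric on the sphere with $\Rm\geq1$ occurs as a link. One would like to know how much of this flexibility is left in the steady case.

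Perelman \cite[11.4]{Per02} and Ni \cite{Ni05} showed that a non-flat ancient flow with bounded $\Rm\geq 0$ has zero asymptotic volume ratio, so its cone has dimension less than $n$. In dimension four, the cone of a non-collapsed positively curved soliton with $\mathbb Z_2\times O(3)$ symmetry is a ray \cite{HS26,HHS26}; see also the symmetry and classification theorems of Fang \cite{Fan26a,Fan26b} and Deng \cite{Den26}. The ideal boundary of $\mathcal S^{p,q}_\theta$ is a doubly warped product \cite[Theorem 5.1]{LP25}, but its warping functions were only shown to be monotone, concave and Lipschitz. We are not aware of any earlier general restriction on the curvature of the cone beyond its sign. Our main theorem says that the cone is flat, up to the action of a compact group.

\begin{thm}\label{thm main}
Let $(M^n,g(t))_{t\leq0}$ be a complete non-compact ancient Ricci flow with bounded non-negative curvature operator, for example a steady gradient Ricci soliton with $\Rm\geq0$. There exist $d\leq n$ and a compact subgroup $G\subset O(d)$ such that the asymptotic cone of $(M,g(0))$ is isometric to a convex subcone of $\R^d/G$.

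If the flow is $\kappa$-non-collapsed, then $G$ can be taken finite. If in addition its asymptotic shrinkers are simply connected, then $G$ can be taken trivial.
\end{thm}

In other words, the ideal boundary is a convex subset of a quotient of the unit round sphere.

\begin{rmk}
The group $G$ cannot be omitted. The quotient of $\R\times\mathbb C^m$ by $(x,z)\mapsto(x+1,e^{i\alpha}z)$, with $\alpha/\pi$ irrational, is flat and has asymptotic cone $\mathbb C^m/\Sp^1$. Its product with the Bryant soliton is a steady soliton whose cone is not locally Euclidean when $m\geq2$. We expect that $G$ can be taken trivial whenever $M$ is simply connected, but we do not prove this.
\end{rmk}

A key step in Perelman's argument is that, by Hamilton's strong maximum principle, a piece of a non-flat cone cannot be the final slice of a smooth Ricci flow with $\Rm\geq0$. This cannot be applied to the cones above. They have lower dimension than $M$, and the curvature of $r^{-2}g$ is typically unbounded near every one of their points. We deduce Theorem \ref{thm main} from the following substitute, which allows arbitrary collapse and needs no uniform curvature bound. The terminology is explained in Section \ref{s2}.

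\begin{thm}\label{thm limit}
Let $(M_j^n,g_j(t))_{t\in[-2,0]}$ be complete Ricci flows, each with bounded non-negative curvature operator. Suppose that $(M_j,g_j(0),o_j)$ converges to $(Z,o)$ in the pointed Gromov--Hausdorff sense.
\begin{enumerate}[(i)]
\item $Z$ embeds isometrically in a quotient $(\R^k\times Y_1\times\dots\times Y_m)/\Gamma$ with $k+m\leq n$. Each $Y_i$ is a non-negatively curved space which is either bounded, or contains no line and no flat triangle. The group $\Gamma$ respects the product.
\item If $Z$ is a metric cone with vertex $o$, then it is isometric to a convex subcone of $\R^d/G$, for some $d\leq n$ and some compact $G\subset O(d)$.
\end{enumerate}
\end{thm}

By a diagonal argument, (ii) applies to every tangent cone of every such $Z$. This includes the tangent cones of the backward limits of compact ancient flows, at any choice of scales.

For steady solitons, the cone also determines the growth of the potential and the size of the curvature at infinity.

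\begin{thm}\label{thm potential}
Let $(M,g,f)$ be a non-flat steady gradient Ricci soliton with non-negative sectional curvature, scaled so that $\Sc+|\nabla f|^2=1$, where $\Sc$ is the scalar curvature. There is a unique $e\in M(\infty)$ such that every ray $\gamma$ satisfies
\[
\lim_{s\to\infty}\frac{f(\gamma(s))}{s}=\cos\measuredangle(e,\gamma).
\]
If $\Ric>0$ and $f$ has a critical point, then $\varrho:=\max_{M(\infty)}\measuredangle(e,\cdot)<\frac\pi2$ and $\limsup_{x\to\infty}\Sc(x)=\sin^2\varrho$.
\end{thm}

The last formula extends Lai's formula for three-dimensional flying wings \cite{Lai24}. That a ray forces the curvature to decay is already contained in \cite{HS26}. Finally, for the examples of \cite{LP25} we can remove the group $G$, and this determines the warping functions.

\begin{cor}\label{cor pq}
The ideal boundary of $\mathcal S^{p,q}_\theta$ is a point, an interval, or a geodesic ball in the unit round sphere $\Sp^p$ or $\Sp^q$.
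\end{cor}

We do not decide here which of these alternatives occurs for given $p,q,\theta$.

\medskip
\textbf{Outline.} Section \ref{s2} collects the results we quote. In Section \ref{s3} we move back in time by a small amount $\tau$. Using a variant of Bamler's $H_n$-centres \cite{Bam20}, we embed the final slice in the slice at time $-\tau$ with additive error $C\sqrt\tau$, and we show that the earlier slice has locally bounded curvature. We then prove that, in the limit $j\to\infty$, the non-zero eigenvalues of its curvature operator stay away from zero uniformly as $\tau\downarrow0$. In Section \ref{s4} we unfold the collapsed limit at time $-\tau$ into a de Rham product, and the eigenvalue bound rules out flat triangles in its unbounded curved factors. The use of frame bundles here goes back to Fukaya \cite{Fuk88}, and the construction is a concrete version of the universal cover of Lott's limit groupoid \cite{Lot07}. A cone has many flat triangles, which in Section \ref{s5} forces it into a Euclidean part of the product. Theorem \ref{thm potential} and Corollary \ref{cor pq} are proved in Section \ref{s6}.

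\section{Preliminaries}\label{s2}

\subsection{Metric geometry}
We refer to \cite{AKP,BBI} for this subsection. Geodesics in metric spaces are minimising and have constant speed. A complete geodesic space is \emph{non-negatively curved} if it satisfies the four-point comparison: for any $p,x,y,z$, the three Euclidean comparison angles at $p$ sum to at most $2\pi$. This class is closed under products. In such a space:
\begin{enumerate}[(M1)]
\item The function $d(p,\sigma(s))^2-|\sigma'|^2s^2$ is concave along every geodesic $\sigma$. Comparison angles are non-increasing along geodesics issuing from a common point.
\item Geodesics do not branch. A geodesic which can be extended is the only geodesic between its endpoints.
\item If the space contains a line, it splits off a factor $\R$.
\end{enumerate}
A \emph{flat triangle} consists of a point $p$ and a non-constant unit speed geodesic $\sigma$ such that $d(p,\sigma(s))^2=(s-\alpha)^2+\beta^2$ for some constants $\alpha\in\R$ and $\beta>0$.

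Given a group $\Gamma$ of isometries of $\tilde X$, we write $X=\tilde X/\Gamma$ if there is a surjection $\pi:\tilde X\to X$ with
\[
d(\pi a,\pi b)=\min_{\gamma\in\Gamma}d(a,\gamma b)\qquad\text{for all }a,b\in\tilde X.
\]
We say that $\Gamma$ \emph{respects} the product $\R^k\times Y_1\times\dots\times Y_m$ if each element acts by an isometry of $\R^k$, together with isometries $Y_i\to Y_{i'}$ for some permutation $i\mapsto i'$. A \emph{convex subcone} of a cone is a closed scale-invariant subset, any two points of which are joined inside it by a geodesic of the ambient cone. In a cone with vertex $o$ we write $|x|=d(o,x)$.

To avoid passing to subsequences we fix a non-principal ultrafilter $\omega$ on $\mathbb N$ and take limits along $\omega$. The limit of pointed geodesic spaces is complete and geodesic, and the four-point comparison passes to it. It agrees with the pointed Gromov--Hausdorff limit when that exists.

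\subsection{Ricci flow}
Consider a complete Ricci flow with bounded curvature and $\Sc\geq0$. Let $K(x,t;y,s)$ be its heat kernel, and let $\nu_{x,t;s}=K(x,t;\cdot,s)\,d\mathrm{vol}_{g(s)}$ for $s<t$. These are probability measures. Every supersolution $u$ of the heat equation with at most linear growth satisfies
\begin{equation}\label{eq super}
u(x,t)\geq\int u(\cdot,s)\,d\nu_{x,t;s}.
\end{equation}
We write $d_s$ for the distance of $g(s)$, and $W_s$ for the associated $1$-Wasserstein distance. The next lemma is due to Bamler \cite[Lemma 2.7, Corollary 3.7, Proposition 5.13]{Bam20}; see the appendix of \cite{Bam21} for non-compact flows.

\begin{lem}\label{lem bamler}
Let $\nu_s=\nu_{x,t;s}$ and $\nu'_s=\nu_{x',t';s}$, with the convention $\nu_{x,t;t}=\delta_x$.
\begin{enumerate}[(a)]
\item $W_s(\nu_s,\nu'_s)$ is non-decreasing in $s$.
\item $\iint d_s^2\,d\nu_s\,d\nu_s\leq H_n(t-s)$, for a dimensional constant $H_n$.
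\item $\int\big(|\nabla\log K(x,t;\cdot,s)|^2+\Sc\big)\,d\nu_s\leq\frac{n}{2(t-s)}$.
\end{enumerate}
\end{lem}

Suppose now that $\Rm\geq0$ and that the flow is defined on $[-2,0]$. Hamilton's Harnack inequality \cite{Ham93} gives
\begin{equation}\label{eq harnack}
\Sc(y,s)\leq2\,\Sc(z,t)\exp\left(\frac{d_s(y,z)^2}{2(t-s)}\right),\qquad-1\leq s<t\leq0.
\end{equation}
In an evolving orthonormal frame the curvature operator satisfies $(\partial_t-\Delta)\Rm=Q(\Rm)$, where $Q(\Rm)\geq0$. Hence the sum of its lowest $l$ eigenvalues is a supersolution of the heat equation, for every $l$. We also use the strong maximum principle \cite[\S8]{Ham86}, which does not need completeness.

\begin{lem}\label{lem smp}
For a Ricci flow with $\Rm\geq0$ on $B\times[t_0,t_1]$, with $B$ connected, the image of $\Rm$ at time $t_1$ is a parallel subbundle of $\Lambda^2TB$.
\end{lem}

To see that the final time is included, recall that the rank is non-decreasing in time. On some interval $(t_1-\delta,t_1)$ it is therefore constant, and there the kernel is parallel and independent of time. By continuity this subbundle lies in the kernel at time $t_1$. By monotonicity of the rank, it is the whole kernel.

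\subsection{Holonomy}\label{ss hol}
We refer to \cite[Chapter 10]{Bes} and \cite{Sim62}. If the image of $\Rm$ is parallel, then it is the local holonomy algebra $\h\subset\mathfrak{so}(n)=\Lambda^2\R^n$. There are orthogonal decompositions
\begin{equation}\label{eq derham}
\R^n=E_0\oplus E_1\oplus\dots\oplus E_m,\qquad\h=\h_1\oplus\dots\oplus\h_m,
\end{equation}
where $\h_i$ is the Lie algebra of a compact connected group $H_i\subset SO(E_i)$ acting irreducibly on $E_i$, and $\dim E_i\geq2$ for $i\geq1$. In normal coordinates the metric is the product of a flat factor tangent to $E_0$ and factors tangent to $E_i$ with holonomy $H_i$.

By the Berger--Simons theorem, either the $i$-th factor is locally symmetric or $H_i$ is transitive on the unit sphere of $E_i$. Let $\Pi$ denote the orthogonal projection onto $\h$. In the transitive case $\h_iv=v^\perp\cap E_i$ for every non-zero $v\in E_i$, so no non-zero simple $2$-vector of $E_i$ is orthogonal to $\h_i$. There are finitely many transitive groups up to conjugacy. Thus there is $c_n>0$ with
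\begin{equation}\label{eq transitive}
|\Pi(v\wedge w)|^2\geq c_n|v\wedge w|^2\qquad\text{for }v,w\in E_i.
\end{equation}
In either case, for $v\in E_i$ and an orthonormal basis $e_b$ of $E_i$, irreducibility gives
\begin{equation}\label{eq schur}
\sum_b|\Pi(v\wedge e_b)|^2=\frac{2\dim\h_i}{\dim E_i}|v|^2\geq\frac2n|v|^2.
\end{equation}

\section{Moving Backwards in Time}\label{s3}

The purpose of this section is to replace the final slice of a flow by an earlier slice on which the curvature is controlled. Unless stated otherwise, $C$ denotes a dimensional constant.

\begin{lem}\label{lem drift}
On a complete Ricci flow with bounded curvature and $\Ric\geq0$,
\[
\int d_0(x,\cdot)\,d\nu_{x,0;-\tau}\leq\sqrt{2n\tau}.
\]
\end{lem}

\begin{proof}
Since $g(s)\geq g(0)$ for $s\leq0$, the function $\varphi=d_0(x,\cdot)$ is $1$-Lipschitz for every $g(s)$. The conjugate heat equation and Lemma \ref{lem bamler}(c) give
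\[
\left|\frac d{ds}\int\varphi\,d\nu_{x,0;s}\right|=\left|\int\langle\nabla\varphi,\nabla\log K\rangle\,d\nu_{x,0;s}\right|\leq\sqrt{\frac n{2|s|}}.
\]
Now integrate over $s\in(-\tau,0)$.
\end{proof}

\begin{lem}\label{lem centre}
Let $(M^n,g(t))_{t\in[-2,0]}$ be complete with bounded $\Rm\geq0$. For every $x\in M$ and $\tau\in(0,\frac12]$ there is a point $z=z(x,\tau)$ such that
\begin{enumerate}[(i)]
\item $d_0(x,z)\leq C\sqrt\tau$;
\item $\int d_{-\tau}(z,\cdot)\,d\nu_{x,0;-\tau}\leq C\sqrt\tau$;
\item $\Sc(y,s)\leq C\tau^{-1}\exp\big(d_{-\tau}(y,z)^2/\tau\big)$ for all $y\in M$ and $s\in[-1,-\tau]$.
\end{enumerate}
For any choice of such points and all $x,y\in M$,
\begin{equation}\label{eq embed}
\big|d_{-\tau}\big(z(x,\tau),z(y,\tau)\big)-d_0(x,y)\big|\leq C\sqrt\tau.
\end{equation}
\end{lem}

\begin{proof}
Put $t=-\tau/2$ and $\mu=\nu_{x,0;t}$. Consider the three non-negative functions
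\[
z\mapsto d_0(x,z),\qquad z\mapsto\Sc(z,t),\qquad z\mapsto W_t(\delta_z,\mu).
\]
By Lemmas \ref{lem drift} and \ref{lem bamler}, their $\mu$-averages are at most $\sqrt{n\tau}$, $n/\tau$ and $\sqrt{H_n\tau}$ respectively. By Markov's inequality there is a point $z$ at which each is at most four times its bound. This gives (i). Applying \eqref{eq harnack} from $(y,-\tau)$ to $(z,t)$, and then from $(y,s)$ to $(y,-\tau)$, gives (iii).

For (ii), let $s\in[-\tau,t)$, $\sigma=t-s$ and $d=d_s(z,\cdot)$. By \eqref{eq harnack}, $\Ric\leq C/\sigma$ on $\{d\leq\sqrt\sigma\}$. Outside this ball, \cite[Lemma 8.3(a)]{Per02} gives $\heat d\geq-C/\sqrt\sigma$. Inside it we have $\partial_sd^2\geq-C$ and $\Delta d^2\leq2n$. Hence, everywhere and in the barrier sense,
\[
\heat d^2\geq-C\big(1+d/\sqrt\sigma\big).
\]
It follows that $\rho=(d^2+\sigma)^{1/2}$ satisfies $\heat\rho\geq-C/\sqrt\sigma$. Thus $\rho-2C\sqrt\sigma$ is a supersolution which vanishes at $(z,t)$, and \eqref{eq super} yields
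\[
\int d_{-\tau}(z,\cdot)\,d\nu_{z,t;-\tau}\leq C\sqrt\tau.
\]
Since $W_{-\tau}(\nu_{z,t;-\tau},\nu_{x,0;-\tau})\leq W_t(\delta_z,\mu)\leq C\sqrt\tau$, we obtain (ii).

The lower bound for $d_{-\tau}$ in \eqref{eq embed} follows from (i) and $d_{-\tau}\geq d_0$. The upper bound follows from (ii) and $W_{-\tau}(\nu_{x,0;-\tau},\nu_{y,0;-\tau})\leq d_0(x,y)$.
\end{proof}

The slices at time $-\tau$ may still collapse, so we describe their limits locally. Let $(N_j,h_j,z_j)$ be complete pointed Riemannian $n$-manifolds. Assume that for each $\Lambda$, the curvature and each of its covariant derivatives are bounded on $B(z_j,\Lambda)$ uniformly in $j$. Given orthonormal frames $u_j$ at points of $B(z_j,\Lambda)$, pull back $h_j$ to a ball $B(0,r)\subset\R^n$ by the corresponding exponential maps, where $r=r(\Lambda)>0$ is small. These metrics converge smoothly along $\omega$. We call the limit a \emph{local model} within distance $\Lambda$.

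\begin{defn}\label{defn regular}
Let $c:(0,\infty)\to(0,\infty)$ be a function. A sequence $(N_j,h_j,z_j)$ as above, with $\Rm\geq0$, is \emph{$c$-regular} if:
\begin{enumerate}[(1)]
\item in every local model, the image of $\Rm$ is parallel;
\item at the origin of every local model within distance $\Lambda$, each non-zero eigenvalue of $\Rm$ is at least $c(\Lambda)$.
\end{enumerate}
\end{defn}

The point of the next proposition is that $c$ does not depend on $\tau$.

\begin{prop}\label{prop gap}
Let $(M_j,g_j(t),o_j)$ be as in Theorem \ref{thm limit}, and set $z_j(\tau)=z(o_j,\tau)$. There exist $\tau_0>0$ and a function $c$ such that $(M_j,g_j(-\tau),z_j(\tau))$ is $c$-regular for every $\tau\in(0,\tau_0)$.
\end{prop}

\begin{proof}
Fix $\tau\in(0,\frac12]$. Lemma \ref{lem centre}(iii) and Shi's local estimates bound the curvature and its derivatives on bounded balls of $g_j(-\tau)$, at all times in $[-\frac34,-\tau]$. So every local model is the final slice of a Ricci flow with $\Rm\geq0$, and (1) follows from Lemma \ref{lem smp}. A geodesic of bounded length from $z_j(\tau)$ is covered by a bounded number of overlapping charts. Hence all local models at time $-\tau$ have curvature operators of the same rank $k(\tau)$.

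Choose $\tau_0\in(0,\frac12]$ at which this rank takes its largest value $k_0$. If $k_0=0$ there is nothing left to prove. Otherwise, let $\lambda_j$ be the sum of the lowest $\binom n2-k_0+1$ eigenvalues of $\Rm(g_j(t))$. This is a bounded non-negative supersolution of the heat equation. For each $\Lambda$,
\[
b(\Lambda):=\lim_\omega\ \inf\big\{\lambda_j(y,-\tau_0):d_{-\tau_0}(y,z_j(\tau_0))\leq\Lambda\big\}>0,
\]
since otherwise some local model at time $-\tau_0$ would have rank less than $k_0$.

Now let $\tau<\tau_0$ and $d_{-\tau}(y,z_j(\tau))\leq\Lambda$. By Lemma \ref{lem bamler}(a) and Lemma \ref{lem centre}(ii),
\[
W_{-\tau_0}(\nu_{y,-\tau;-\tau_0},\nu_{o_j,0;-\tau_0})\leq W_{-\tau}(\delta_y,\nu_{o_j,0;-\tau})\leq\Lambda+C.
\]
Using Lemma \ref{lem centre}(ii) at $\tau_0$, the mean distance from $z_j(\tau_0)$ under $\nu_{y,-\tau;-\tau_0}$ is at most $\Lambda+2C$. This measure therefore gives mass at least $\frac12$ to the ball of radius $2\Lambda+4C$. By \eqref{eq super}, for any sequence $y_j$ of such points,
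\[
\lim_\omega\lambda_j(y_j,-\tau)\geq\tfrac12\,b(2\Lambda+4C)=:c(\Lambda).
\]
As $k(\tau)\leq k_0$, the lowest $\binom n2-k_0$ eigenvalues vanish in the local model at $y_j$. The next eigenvalue is thus at least $c(\Lambda)$, which proves (2).
\end{proof}

\section{Unfolding the Limit}\label{s4}

In this section we prove a de Rham theorem for the limit of a regular sequence. Universal covers of the manifolds in the sequence would not be enough, because simply connected manifolds can collapse with bounded curvature. We work with frames instead.

\begin{prop}\label{prop unfold}
Let $(X,z)$ be the limit of a $c$-regular sequence of $n$-manifolds. Then
\[
X=(\R^k\times L_1\times\dots\times L_m)/\Gamma,\qquad k+2m\leq n,
\]
where $\Gamma$ respects the product, and $m=0$ only if all local models are flat. Each $L_i$ is a pointed geodesic space satisfying the four-point comparison, and the base point of the product lies over $z$. Moreover, each $L_i$ has one of the following two properties.
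\begin{enumerate}[(A)]
\item Its diameter is bounded in terms of $n$ and $c(1)$.
\item If $p,x,y\in L_i$ lie at distance less than $\Lambda$ from the base point, then $x$ and $y$ are joined by a unit speed geodesic $\sigma$ along which $\varphi=d(p,\sigma(\cdot))^2$ satisfies, as a distribution,
\begin{equation}\label{eq strict}
\varphi''\leq2-\tfrac23c_n\,c(3\Lambda)\left(\varphi-\tfrac14(\varphi')^2\right).
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: frames.} Give the orthonormal frame bundle of $N_j$ its standard metric, and choose a base frame over $z_j$. Let $(P,u_0)$ be the limit of these pointed spaces. For $v\in\R^n$, define the \emph{move} $u\mapsto u[v]$ by parallel transport of the frame $u$ for unit time along the geodesic with initial velocity $uv$. By the curvature bounds, the map $(u,v)\mapsto u[v]$ and the components of the curvature tensor are Lipschitz on bounded sets, uniformly in $j$. They therefore pass to $P$, as does the right action of $O(n)$. We compose these transformations on the right, so that $A[v]A^{-1}=[Av]$ for $A\in O(n)$.

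The projection $\mathrm{pr}:P\to X$ has the $O(n)$-orbits as its fibres. Minimising geodesics in $N_j$ show that for $u\in P$ and $x\in X$ there is $v$ with
\begin{equation}\label{eq reach}
\mathrm{pr}(u[v])=x,\qquad|v|=d(\mathrm{pr}(u),x).
\end{equation}
Each $u\in P$ has a local model. The frame bundle of that model maps to $P$, and this map intertwines the moves and the $O(n)$ actions and preserves curvature.

\medskip
\emph{Step 2: commuting groups.} Let $\h(u)\subset\mathfrak{so}(n)$ be the image of the curvature operator in the frame $u$. By regularity it is unchanged by moves. Put $\h=\h(u_0)$, decompose it as in \eqref{eq derham}, and set
\[
P_0=\{u\in P:\h(u)=\h\}.
\]
This set is invariant under moves and under the normaliser $\mathcal N$ of $\h$ in $O(n)$. By \eqref{eq reach} it surjects onto $X$. Two of its points over the same point of $X$ differ by an element of $\mathcal N$. Note that $\mathcal N$ preserves $E_0$ and permutes the other $E_i$, together with the groups $H_i$.

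The local models at points of $P_0$ are products, and their radii are bounded below on bounded sets. Subdividing moves into short ones, we conclude that the following identities hold on $P_0$:
\begin{itemize}
\item moves in different summands $E_i$ commute;
\item $[v]=[v_0][v_1]\cdots[v_m]$, where $v_i$ is the component of $v$ in $E_i$;
\item $[v][w]=[v+w]$ for $v,w\in E_0$.
\end{itemize}
For $i\geq1$ let $\G_i$ be the group of transformations of $P_0$ generated by $H_i$ and the moves in $E_i$. These groups commute with each other and with the moves in $E_0$. So the direct product $\G=E_0\times\G_1\times\dots\times\G_m$ acts on $P_0$.

\medskip
\emph{Step 3: the factors.} Let $L_i=(u_0\G_i)/H_i$, with base point $u_0H_i$. Define
\[
d(aH_i,bH_i)=\inf\Big\{\sum_{l=1}^N|v_l|:\ v_l\in E_i,\ a[v_1]\cdots[v_N]\in bH_i\Big\}.
\]
This is a metric, because it dominates the distance in $P$ between the compact orbits $aH_i$ and $bH_i$.

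The infimum is attained by a single move. To see this, cut each chain in a minimising sequence into a fixed number of short pieces. In the $i$-th factor of a local model, replace each piece by the minimising geodesic with the same endpoints. This changes the final frame of the piece only by an element of $H_i$. We may thus assume that $N$ is fixed, and then compactness of the parameters and continuity of the moves give a minimising chain. It has no corners, since a corner could be shortened in a local model. In particular $L_i$ is a geodesic space.

\medskip
\emph{Step 4: curvature of the factors.} Let $t\mapsto a[tv]$, $t\in[0,1]$, be a non-trivial minimising move in $L_i$. Pull back the metrics $h_j$ by Fermi coordinates along the corresponding geodesics in $N_j$, extended slightly at both ends. In the limit we get a smooth simply connected tube around a geodesic, on which $E_i$ is a parallel distribution. A curve tangent to $E_i$ in this tube can be approximated by broken geodesics tangent to $E_i$. Its length therefore bounds from above the distance in $L_i$ between the images of its endpoints. Hence the first and second variation formulas, for variations tangent to $E_i$, give upper barriers for the distance in $L_i$, just as on a manifold.

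Let $\sigma$ be a unit speed minimising move and let $\varphi=d(p,\sigma(\cdot))^2$. Fix $s_0$ and a minimising move $t\mapsto a[tv]$ from $p$ to $\sigma(s_0)$. Let $w\in E_i$ be the velocity of $\sigma$ at $s_0$ in the frame $a[v]$. The energy of the variation with variation field $tw$ is an upper barrier $\psi$ for $\varphi$ at $s_0$, with
\begin{equation}\label{eq barrier}
\psi'(s_0)=2\langle v,w\rangle,\qquad\psi''(s_0)=2-2\int_0^1t^2\,\Rm_{a[tv]}(v\wedge w,v\wedge w)\,dt.
\end{equation}
(If $v=0$, use $\psi=(s-s_0)^2$.) As $\Rm\geq0$, the function $\varphi-s^2$ is concave. Combining this with the first variation, we get the hinge comparison: the comparison angle between two minimising moves from the same frame is at most the angle between their initial vectors. The four-point comparison follows.

Suppose first that $H_i$ is not transitive on the unit sphere of $E_i$. Then the $i$-th factor of every local model is locally symmetric, so the eigenvalues of $\Rm$ on $\h_i$ are constant on $u_0\G_i$. They are at least $c(1)$. By \eqref{eq schur}, the Ricci curvature on $E_i$ is at least $2c(1)/n$. Myers' argument now bounds the length of minimising moves, which gives (A).

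Suppose instead that $H_i$ is transitive. In the situation of (B), the moves from $p$ to points of $\sigma$ stay within distance $3\Lambda$ of the base point. Along them, regularity and \eqref{eq transitive} give
\[
\Rm(v\wedge w,v\wedge w)\geq c_n\,c(3\Lambda)\big(|v|^2-\langle v,w\rangle^2\big).
\]
At almost every $s_0$ the semiconcave function $\varphi$ is twice differentiable, and there $\varphi=|v|^2$, $\varphi'=2\langle v,w\rangle$ and $\varphi''\leq\psi''$. The singular part of $\varphi''$ is non-positive. So \eqref{eq barrier} implies \eqref{eq strict}.

\medskip
\emph{Step 5: the group.} Let $S_i\subset\G_i$ be the stabiliser of $u_0$, and put $S=\{0\}\times\prod S_i$ and $H=\{0\}\times\prod H_i$. Then
\[
\tilde X:=E_0\times L_1\times\dots\times L_m=S\backslash\G/H,
\]
and $\pi(S\delta H)=\mathrm{pr}(u_0\delta)$ defines a surjection $\pi:\tilde X\to X$. By Steps 2 and 3, any two points of $\tilde X$ are joined by a single move whose length is their distance in the product metric. Hence $\pi$ is $1$-Lipschitz. By \eqref{eq reach}, for $a\in\tilde X$ and $x\in X$ there is $b\in\pi^{-1}(x)$ with $d(a,b)=d(\pi a,x)$.

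The group $\mathcal N$ acts on $\G$ by conjugation. Define
\[
\Gamma=\{(\gamma,A)\in\G\rtimes\mathcal N:\ u_0\gamma A=u_0\},\qquad(\gamma,A)\cdot S\delta H=S\,\gamma A\delta A^{-1}H.
\]
This action is well defined. Indeed $A$ normalises $H$, and if $\xi\in S_i$ and $AE_i=E_{i'}$, then $\gamma A\xi A^{-1}\gamma^{-1}$ belongs to $\G_{i'}$ and fixes $u_0$, so it lies in $S_{i'}$. The element $(\gamma,A)$ takes a move $[v]$ to a move $[Av]$. It is therefore an isometry respecting the product. It also preserves $\pi$, since $u_0\gamma A\delta A^{-1}=u_0\delta A^{-1}$.

Conversely, if $\pi(S\delta H)=\pi(S\delta'H)$, then $u_0\delta'A=u_0\delta$ for some $A\in\mathcal N$. The element $(\delta'A\delta^{-1}A^{-1},A)$ lies in $\Gamma$ and takes $S\delta H$ to $S\delta'H$. Thus the fibres of $\pi$ are the orbits of $\Gamma$, and $X=\tilde X/\Gamma$.
\end{proof}

We now pass to a second limit, which in our application corresponds to $\tau\downarrow0$.

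\begin{prop}\label{prop second}
For each $l\in\mathbb N$ let $(X^l,z^l)$ be the limit of a $c$-regular sequence of $n$-manifolds, with $c$ independent of $l$. Then the limit $X^\infty$ of $(X^l,z^l)$ has the form
\[
X^\infty=(\R^k\times Y_1\times\dots\times Y_m)/\Gamma,\qquad k+m\leq n,
\]
with $Y_i$ and $\Gamma$ as in Theorem \ref{thm limit}(i). If $k+m=n$, then for $\omega$-almost every $l$ all local models of the $l$-th sequence are flat.
\end{prop}

\begin{proof}
Apply Proposition \ref{prop unfold} for each $l$. The numbers $k,m$, and which of (A) and (B) holds for each factor, are constant for $\omega$-almost all $l$. Let $Y_i$ be the limit of the pointed spaces $L_i^l$; it is non-negatively curved. Let $\Gamma$ consist of the limits of sequences $\gamma_l\in\Gamma^l$ which move the base points by a bounded amount. It respects the product, and the formula for the quotient distance passes to the limit. Factors of type (A) have bounded limits.

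Let $Y_i$ be a limit of factors of type (B), and suppose that $d(p,\sigma(s))^2=(s-\alpha)^2+\beta^2$ along a non-constant unit speed geodesic $\sigma$ in $Y_i$. After shortening $\sigma$ it is the only geodesic between its endpoints, by (M2). It is then the limit of geodesics $\sigma_l$ as in (B). The corresponding functions $\varphi_l$ are uniformly Lipschitz and uniformly semiconcave. So along a subsequence they converge uniformly to $\varphi=(s-\alpha)^2+\beta^2$, and their derivatives converge boundedly almost everywhere. Since $\varphi-\frac14(\varphi')^2=\beta^2$, the limit of \eqref{eq strict} reads $2\leq2-c'\beta^2$ for some $c'>0$. Hence $\beta=0$, and $Y_i$ contains no flat triangle.

If such a $Y_i$ contains a line, then by (M3) it splits as $\R\times Y'$, and $Y'$ must be a point. We absorb these factors into $\R^k$. This does not change $k+m$, and $\Gamma$ still respects the product. The last assertion follows from the inequality $k+2m\leq n$ in Proposition \ref{prop unfold}.
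\end{proof}

\section{Conical Limits}\label{s5}

It remains to locate a cone inside the product. This step is purely metric.

\begin{prop}\label{prop cone}
Let $\tilde X=\R^k\times Y_1\times\dots\times Y_m$ and $\Gamma$ be as in Theorem \ref{thm limit}(i). Suppose that a complete geodesic metric cone $\mathcal C$ embeds isometrically in $\tilde X/\Gamma$. Then $\mathcal C$ is isometric to a convex subcone of $\R^d/G$, where $d\leq k+m$ and $G\subset O(d)$ is compact.
\end{prop}

\begin{proof}
Regard $\mathcal C$ as a subset of $\tilde X/\Gamma$, and let $\pi$ be the quotient map. Choose a point $\tilde o$ over the vertex $o$, and take its Euclidean component as the origin of $\R^k$. Let $\Gamma_0$ be the stabiliser of $\tilde o$, and set
\[
\mathcal K=\{a\in\tilde X:\ \pi a\in\mathcal C,\ d(\tilde o,a)=|\pi a|\}.
\]
Then $\pi(\mathcal K)=\mathcal C$, and $\Gamma_0$ preserves $\mathcal K$. We write $a_i$ for the component of $a$ in $Y_i$, and $s_i(a)=d(\tilde o_i,a_i)$.

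\begin{claim}\label{claim ray}
Let $a\in\mathcal K$ lie over $x\neq o$. There is a ray from $\tilde o$ through $a$ which, for each $\lambda\geq1$, passes through a point $a^\lambda\in\mathcal K$ over $\lambda x$. Moreover, $\Gamma_0$ is transitive on $\mathcal K\cap\pi^{-1}(x)$.
\end{claim}

\begin{proof}[Proof of Claim]
Choose $a^\lambda$ over $\lambda x$ with $d(a,a^\lambda)=(\lambda-1)|x|$. Let $o'$ be any point over $o$ with $d(o',a)=|x|$. Since $d(o',a^\lambda)\geq\lambda|x|$, the point $a$ lies on a geodesic from $o'$ to $a^\lambda$. As geodesics do not branch, $o'=\tilde o$ and the points $a^\lambda$ lie on a single ray from $\tilde o$. If $\gamma a\in\mathcal K$ for some $\gamma\in\Gamma$, we may take $o'=\gamma^{-1}\tilde o$, and so $\gamma\in\Gamma_0$.
\end{proof}

The components of a ray in a product are rays or points. Hence for $a\in\mathcal K$, either $a_i=\tilde o_i$ or $a_i$ lies on a ray from $\tilde o_i$. By (M2) that ray is unique. In particular $a_i=\tilde o_i$ whenever $Y_i$ is bounded.

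\begin{claim}\label{claim pair}
Let $a\in\mathcal K$ lie over $x$, and let $y\in\mathcal C$. There is $b\in\mathcal K$ over $y$ with $d(a,b)=d(x,y)$, such that $a$ and $b$ have a midpoint in $\mathcal K$. For each $i$, either $a_i=b_i=\tilde o_i$, or $a_i$ and $b_i$ lie on a common ray from $\tilde o_i$.
\end{claim}

\begin{proof}[Proof of Claim]
We may assume $x\neq y$. Let $x'$ be a midpoint of $x$ and $y$ in $\mathcal C$. Because $\mathcal C$ is a cone,
\begin{equation}\label{eq median}
|x'|^2=\tfrac12|x|^2+\tfrac12|y|^2-\tfrac14d(x,y)^2.
\end{equation}
Choose $a'\in\mathcal K$ over $x'$. Then choose $a''$ over $x$ and $b$ over $y$, both at distance $\frac12d(x,y)$ from $a'$. Since $d(a'',b)\geq d(x,y)$, equality holds, and $a'$ is the midpoint of a unit speed geodesic $\sigma$ from $a''$ to $b$. By (M1),
\[
|x'|^2=d(\tilde o,a')^2\geq\tfrac12d(\tilde o,a'')^2+\tfrac12d(\tilde o,b)^2-\tfrac14d(x,y)^2.
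\]
Also $d(\tilde o,a'')\geq|x|$ and $d(\tilde o,b)\geq|y|$. Comparing with \eqref{eq median}, all of these are equalities. So $a'',b\in\mathcal K$, and the concave function $d(\tilde o,\sigma(s))^2-s^2$ is affine. By Claim \ref{claim ray} we may apply an element of $\Gamma_0$ and assume that $a''=a$.

This affine function is the sum, over the factors, of the corresponding concave functions. Each of them is therefore affine. Fix $i$ with $a_i\neq b_i$, so that $Y_i$ is unbounded. Parametrising $\sigma_i$ by arclength $t$, we get $d(\tilde o_i,\sigma_i(t))^2=(t-\alpha)^2+\beta'$ for some constants $\alpha,\beta'$. Here $\beta'\geq0$ since distance functions are $1$-Lipschitz, and then $\beta'=0$ since $Y_i$ has no flat triangles. Consequently
\[
d(a_i,b_i)=|s_i(a)-s_i(b)|\qquad\text{or}\qquad d(a_i,b_i)=s_i(a)+s_i(b).
\]
In the first case one of $a_i,b_i$ lies between $\tilde o_i$ and the other, and by (M2) they are on a common ray.

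Suppose that the first case fails, so that $s_i(a),s_i(b)>0$. For $\lambda\geq1$ we have
\[
d(a^\lambda,b^\lambda)\geq d(\lambda x,\lambda y)=\lambda\,d(a,b).
\]
By monotonicity of comparison angles, the opposite inequality holds in each factor. So equality holds in each factor, and $d(a_i^\lambda,b_i^\lambda)=\lambda(s_i(a)+s_i(b))$ for all $\lambda\geq1$. The rays through $a_i$ and $b_i$ then form a line in $Y_i$, which is impossible.
\end{proof}

Call $\{i:s_i(a)>0\}$ the support of $a$. Its cardinality is invariant under $\Gamma_0$. In Claim \ref{claim pair}, the support of the midpoint is the union of the supports of $a$ and $b$. Choose $a^*\in\mathcal K$ whose support $I$ has the largest possible cardinality. For $i\in I$ let $r_i$ be the ray from $\tilde o_i$ through $a_i^*$, and put
\[
E=\R^k\times\prod_{i\in I}r_i\times\prod_{i\notin I}\{\tilde o_i\}\subset\tilde X.
\]
With the induced distance, $E$ is isometric to $\R^k\times[0,\infty)^I\subset\R^d$, where $d=k+|I|$. Let $\mathcal K^\circ$ be the set of points of $\mathcal K\cap E$ with support $I$, and let $\mathcal C^\circ=\pi(\mathcal K^\circ)$.

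Apply Claim \ref{claim pair} to $a\in\mathcal K^\circ$ and $y\in\mathcal C$. By maximality the support of $b$ is contained in $I$. Hence $b\in E$, and the midpoint lies in $\mathcal K^\circ$. Repeating with the midpoint in place of $a$ shows that $\mathcal C^\circ$ is dense in $\mathcal C$. Moreover, if $y\in\mathcal C^\circ$ then $b\in\mathcal K^\circ$, by Claim \ref{claim ray}.

Let $\Gamma_1\subset\Gamma_0$ be the subgroup preserving $E$. Its elements act linearly on $\R^k$ and permute the rays $r_i$, so they act on $E$ by orthogonal transformations of $\R^d$. Let $G\subset O(d)$ be the closure of this group of transformations. If $\gamma\in\Gamma_0$ takes one point of $\mathcal K^\circ$ to another, then it permutes the rays $r_i$, and so $\gamma\in\Gamma_1$. By Claim \ref{claim ray}, the fibres of $\mathcal K^\circ\to\mathcal C^\circ$ are thus the orbits of $\Gamma_1$. Together with the previous paragraph, this gives
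\[
d(\pi a,\pi b)=\min_{\gamma\in\Gamma_1}|a-\gamma b|=\min_{\gamma\in G}|a-\gamma b|\qquad\text{for all }a,b\in\mathcal K^\circ.
\]
So $\mathcal C^\circ$ embeds isometrically in $\R^d/G$, and the embedding extends to $\mathcal C$. It takes $o$ to the origin, because $|a|=|\pi a|$ on $\mathcal K^\circ$, and hence takes rays from $o$ to radial rays. Since $\mathcal C$ is complete and geodesic, its image is a convex subcone.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm limit}]
Take $\tau_0$ and $c$ from Proposition \ref{prop gap}, and a sequence $\tau_l\downarrow0$ in $(0,\tau_0)$. Let $X^l$ be the limit of $(M_j,g_j(-\tau_l),z_j(\tau_l))$ in $j$. Represent each $x\in Z$ by a sequence $x_j\in M_j$, using $o_j$ for $o$. Let $\iota_l(x)\in X^l$ be the limit of the points $z(x_j,\tau_l)$. By \eqref{eq embed},
\begin{equation}\label{eq iota}
\big|d(\iota_lx,\iota_ly)-d(x,y)\big|\leq C\sqrt{\tau_l}\qquad\text{for all }x,y\in Z.
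\end{equation}
The limit of the maps $\iota_l$ is therefore an isometric embedding of $Z$ in $X^\infty$. Part (i) follows from Proposition \ref{prop second}, and part (ii) from Proposition \ref{prop cone}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
Fix $o\in M$ and $r_j\to\infty$. The first assertion is Theorem \ref{thm limit}(ii) for the flows $g_j(t)=r_j^{-2}g(r_j^2t)$ based at $o$.

Suppose that the flow is $\kappa$-non-collapsed. We may assume it is not flat, since otherwise $M=\R^n$. From here on constants may depend on $\kappa$. Fix $\tau$, and let $p_j$ be a point where Perelman's reduced distance $\ell$ of $g_j$, based at $(o,0)$, satisfies $\ell(p_j,\tau)\leq n/2$. By \cite[\S7]{Per02}, both $\ell$ and $\tau\Sc$ are bounded by $C$ on $B_{-\tau}(p_j,\sqrt\tau)$. By \cite[Corollary 9.5]{Per02}, $K\geq(4\pi\tau)^{-n/2}e^{-\ell}$. Non-collapsing then shows that this ball has $\nu_{o,0;-\tau}$-measure at least $C^{-1}$. By Lemma \ref{lem centre}(ii), we get $d_{-\tau}(p_j,z_j(\tau))\leq C\sqrt\tau$.

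By \cite[11.2]{Per02}, the spaces $(M,\tau^{-1}g_j(-\tau),p_j)$ converge along $\omega$ to an asymptotic shrinker whose potential is the limit of $\ell$. By \cite{MW17} it has the form $(\R^k\times N)/\Gamma_\tau$, where $N$ is a compact simply connected symmetric space with $\Ric=\frac12g$, and $\Gamma_\tau$ is a finite group preserving $\{0\}\times N$. The diameter of $N$ is at most $C$. Since $0\leq\ell$ and $\ell(p_j,\tau)\leq n/2$, the base point lies within distance $C$ of $\{0\}\times N$. Non-collapsing then bounds $|\Gamma_\tau|$ by $C$.

It follows that $X^l$ is $C\sqrt{\tau_l}$-close to $(\R^k/\Gamma_{\tau_l},0)$ in the pointed Gromov--Hausdorff sense. Hence $X^\infty=\R^k/G$, where $G$ is a finite group which is trivial if the groups $\Gamma_\tau$ are. The embedding of the asymptotic cone in $X^\infty$ takes the vertex to the origin, so its image is a convex subcone.
\end{proof}

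\section{Geometry at Infinity of Steady Solitons}\label{s6}

We finish with the two statements that are specific to solitons. Throughout, $\mathcal C$ is the asymptotic cone.

\begin{proof}[Proof of Theorem \ref{thm potential}]
The function $f$ is convex and $1$-Lipschitz. Its slope along each ray therefore has a limit, and $r^{-1}f$ converges to a $1$-Lipschitz function $F$ on $\mathcal C$ which is homogeneous of degree one.

Let $\gamma:[0,L]\to M$ be a unit speed minimising geodesic and let $0<\delta<L/2$. By \eqref{eq soliton} and the second variation formula,
\[
0\leq\int_\delta^{L-\delta}(f\circ\gamma)''=\int_\delta^{L-\delta}\Ric(\gamma',\gamma')\leq\frac{2(n-1)}\delta.
\]
Taking $\delta$ to be a small multiple of $r$ shows that $F$ is affine along limits of minimising geodesics. By (M2), it is affine along every geodesic of $\mathcal C$.

Next we show that $\max_{M(\infty)}F=1$. Along the flow $g(t)=\phi_t^*g$, the function $f_t=f\circ\phi_t$ satisfies $(\partial_t-\Delta)f_t=-|\nabla f|^2-\Sc=-1$. Thus
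\[
\int f\circ\phi_{-\tau}\,d\nu_{o,0;-\tau}=f(o)+\tau.
\]
On the other hand, $|\nabla f|\leq1$ and Lemma \ref{lem drift} give
\[
\int d_g(o,\phi_{-\tau}(\cdot))\,d\nu_{o,0;-\tau}\leq\tau+\sqrt{2n\tau}.
\]
Letting $\tau\to\infty$, we see that no bound $f\leq a\,d_g(o,\cdot)+b$ with $0\leq a<1$ can hold. So there is $e\in\mathcal C$ with $F(e)=|e|=1$.

Let $x\neq e$ with $|x|=1$, and put $\vartheta=\measuredangle(e,x)$. Then
\[
F(x)\geq\lambda-d(\lambda e,x)\to\cos\vartheta\qquad\text{as }\lambda\to\infty.
\]
Along a geodesic $\sigma:[0,1]\to\mathcal C$ from $e$ to $x$ we have
\[
1+s(F(x)-1)=F(\sigma(s))\leq|\sigma(s)|=1+s(\cos\vartheta-1)+O(s^2),
\]
so $F(x)\leq\cos\vartheta$. This proves the formula for $F$, and the uniqueness of $e$ follows from it.

Assume now that $\Ric>0$ and that $f$ has a critical point $o$. Then $f$ grows at least linearly, so $\mu:=\min_{M(\infty)}F=\cos\varrho$ is positive. By convexity,
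\[
\liminf_{x\to\infty}|\nabla f|(x)\geq\liminf_{x\to\infty}\frac{f(x)-f(o)}{d(o,x)}=\mu.
\]
For the reverse inequality take $\mu'>\mu$, and let $x_r$ minimise the proper function $f-\mu'\min\{d(o,\cdot),r\}$. The minimum value tends to $-\infty$ as $r\to\infty$, so $x_r$ tends to infinity. The function subtracted from $f$ is $\mu'$-Lipschitz, so $|\nabla f|(x_r)\leq\mu'$. Hence $\liminf|\nabla f|=\cos\varrho$, and $\limsup\Sc=\sin^2\varrho$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor pq}]
Let $M=\mathcal S^{p,q}_\theta$, with vertex $o$. By \cite[Theorem 5.1]{LP25},
\[
M(\infty)=[0,L]\times_a\Sp^{p-1}\times_b\Sp^{q-1},\qquad a(L)=b(0)=0,
\]
with $O(p)\times O(q)$ acting on the two spheres. Since the asymptotic volume ratio is zero, one of $a,b$ vanishes identically. If both do, then $M(\infty)$ is a point or an interval. Otherwise, after exchanging $p$ and $q$ if necessary, $a\not\equiv0$ and $b\equiv0$. Then $\mathcal C$ has dimension $p+1$, and it is also the asymptotic cone of $M/O(q)$.

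Let $N\cong\R^{p+1}$ be the fixed point set of $O(q-1)\subset O(q)$. For each $g(t)$ it is totally geodesic and meets the $O(q)$-orbits orthogonally. The quotient $M/O(q)$ is isometric to a half $N_+$ of $N$, which is convex both in $N$ and in $M$. We repeat the proof of Theorem \ref{thm limit} with $N$ in place of $M$.

For $x\in N_+$, replace $z(x,\tau)$ by the point of $N_+$ in its $O(q)$-orbit. This does not increase any distances, so Lemma \ref{lem centre}(i) and the upper bound in \eqref{eq embed} still hold. The lower bound in \eqref{eq embed} follows from (i) as before. Since $o$ is fixed by $O(q)$, the new point $z(o,\tau)$ also satisfies (ii) and (iii).

Along $N$, the subbundle $\Lambda^2TN$ is the part of $\Lambda^2TM$ fixed by $O(q-1)$. So the curvature operator of $M$ preserves it and restricts to that of $N$. The image of this restriction is the fixed part of the image of $\Rm$, and its eigenvalues are eigenvalues of $\Rm$. By Proposition \ref{prop gap}, the sequences $(N,g_j(-\tau_l),z_j(\tau_l))$ are therefore $c$-regular, with $c$ independent of $l$. Let $X^l$ denote their limits. They receive maps $\iota_l$ from $\mathcal C$ satisfying \eqref{eq iota}.

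By Propositions \ref{prop second} and \ref{prop cone},
\[
p+1=\dim\mathcal C\leq d\leq k+m\leq p+1.
\]
So for $\omega$-almost every $l$ the local models are flat. By \eqref{eq iota}, the asymptotic cone of $X^l$ contains $\mathcal C$. Hence $X^l$ has dimension $p+1$ and Euclidean volume growth. The convergence to $X^l$ is then non-collapsed, and so it is smooth. Thus $X^l$ is a complete flat manifold with Euclidean volume growth, that is, $X^l=\R^{p+1}$.

It follows that $\mathcal C$ is a convex cone in $\R^{p+1}$ with non-empty interior. The action of $O(p)$ on its link extends to $\Sp^p$, and the orbits are the distance spheres about the point $r=L$. Therefore $M(\infty)$ is a geodesic ball of radius $L$, and $a(r)=\sin(L-r)$.
\end{proof}

\end{document}
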